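\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cdim}{\operatorname{Cdim}}

\title{Quasiconformality and quasisymmetry\\ in spaces without local cut points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We address the problem of deciding when quasiconformal homeomorphisms between self-similar spaces without local cut points are quasisymmetric. We prove that this always holds below conformal dimension two, with no Poincar\'e inequality or Loewner property, and that the threshold is sharp. The proof gives a dichotomy for arbitrary homeomorphisms: either the map is quasi-M\"obius, or its dilatation blows up at a polynomial rate on a set of positive Hausdorff dimension. Among one-ended hyperbolic groups of conformal dimension less than two, we determine those for which every boundary homeomorphism of finite dilatation is quasisymmetric. We also show that the known rigidity theorems for square and round carpets remain true under pointwise or H\"older assumptions.
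\end{abstract}

\tableofcontents

\section{Introduction}

Much of the usefulness of quasiconformal maps comes from the fact that an infinitesimal condition implies a global one. The \emph{dilatation} of a homeomorphism $f:X\to Y$ between metric spaces at a point $x$ is $H_f(x):=\limsup_{r\to0}H_f(x,r)$, where
$$
H_f(x,r):=\frac{\sup\{d(f(x),f(u)) \mid d(x,u)\le r\}}{\inf\{d(f(x),f(v)) \mid d(x,v)\ge r\}},
$$
and $f$ is \emph{quasiconformal} if the function $H_f$ is bounded. It goes back to Gehring \cite{Geh62} that quasiconformal homeomorphisms of $\mathbb R^n$, $n\ge2$, are quasisymmetric. The statement is false on the line. Heinonen and Koskela proved it for Carnot groups \cite{HK95}, and then for maps from an Ahlfors $Q$-regular Loewner space, $Q>1$, to a $Q$-regular linearly locally connected space \cite{HK98}; see \cite{BKR07} for later refinements. By the work of Bourdon and Pajot \cite{BP99}, their theorem covers the boundaries of right-angled Fuchsian buildings. These arguments need a rich supply of rectifiable curves, in the form of a Poincar\'e inequality, and many natural spaces lack it. The square Sierpi\'nski carpet is one example (see \cite{MTW13}), and Bourdon and Kleiner \cite{BK15} have constructed boundaries of hyperbolic groups that fail even the combinatorial Loewner property. A problem in M.~Kapovich's list \cite{Kap05} asks in what generality quasiconformality implies quasisymmetry. It singles out connected self-similar spaces without local cut points, and boundaries of hyperbolic groups. We show that the implication always holds when the conformal dimension, denoted by $\Cdim$, is less than two.

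\begin{thm}\label{thm:Intro}
Let $X$ and $Y$ be annularly connected compact metric spaces, for instance connected, locally connected, approximately self-similar spaces without local cut points. Assume that both have conformal dimension less than $2$ or, more generally, that their conformal dimensions are finite and satisfy
$$
(\Cdim X-1)(\Cdim Y-1)<1.
$$
Then every homeomorphism $X\to Y$ whose dilatation is finite at every point is quasisymmetric.
\end{thm}

The terminology is recalled in Sections~\ref{subsec:qs} and~\ref{subsec:annular}. No uniform bound on the dilatation is assumed, so the conclusion is stronger than the one that holds on round spheres. The number $2$ cannot be increased, even for maps of dilatation $1$. Indeed, Example~\ref{ex:torus} gives self-similar counterexamples in every conformal dimension greater than $2$, and an annularly connected counterexample in conformal dimension exactly $2$. Local cut points must be excluded too, as the circle shows.

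\paragraph{Above the threshold.} Theorem~\ref{thm:Intro} and Example~\ref{ex:torus} determine exactly the conformal dimensions in which the implication holds for all annularly connected spaces. For self-similar spaces, they leave only the value $2$ undecided. Our counterexamples are not boundaries of groups, and we do not settle the following part of the problem.

\begin{question}
Let $G$ be a hyperbolic group whose boundary is connected, has no local cut point, and has conformal dimension at least $2$. Is every quasiconformal homeomorphism of $\partial G$ quasisymmetric?
\end{question}

\paragraph{Strategy.} We deduce Theorem~\ref{thm:Intro} from a statement about arbitrary homeomorphisms. It allows the dilatation to grow polynomially, and it allows an exceptional set.

\begin{thm}\label{thm:Dichotomy}
Let $X$ and $Y$ be annularly connected compact metric spaces, and let $p,q>1$ satisfy $(p-1)(q-1)<1$.
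\begin{itemize}
\item[(i)] Assume that $X$ is $p$-homogeneous and $Y$ is $q$-homogeneous, and let
$$
0<\beta<\frac{1}{q-1}-(p-1).
$$
There exists a distortion function $\eta$ such that, for every homeomorphism $f:X\to Y$, either $f$ is $\eta$-quasi-M\"obius, or there is a compact set $K\subset X$ of Hausdorff dimension at least $1$ such that
$$
\limsup_{r\to0}\ r^{\beta}H_f(x,r)=\infty\qquad\text{for every }x\in K.
$$
\item[(ii)] Assume only that $\Cdim X<p$ and $\Cdim Y<q$. Then the same alternative holds for some $\beta>0$ and some $\eta$, with $K$ of Hausdorff dimension at least $\beta$.
\end{itemize}
\end{thm}

The proof uses neither modulus nor rectifiable curves. Its basic object is a \emph{comb}: a family of $N$ well-separated balls of $X$ whose images all cross one annulus of $Y$. If $f$ distorts a cross-ratio badly, then, up to exchanging $f$ and $f^{-1}$, two relatively close continua are sent to the two sides of a very thick annulus. The preimage of each sphere of this annulus separates the two continua. In the absence of local cut points, a separating set contains many well-separated points, and this produces a large comb.

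The main observation is that a large comb for $f$ forces a comb for $f^{-1}$ at a smaller scale. Rescale the annulus to unit size. Each of the $N$ images is connected, so it contains about $M$ points at mutual distance $1/M$, whereas the annulus has room for only about $M^q$ such points. When $M$ is slightly less than $N^{1/(q-1)}$, most of these $NM$ points are therefore very close to another image. This gives a comb for $f^{-1}$ of size $M$. One may view the count as a discrete length-area argument. Applying it twice replaces $N$ with roughly $N^{1/((p-1)(q-1))}$, which is much larger than $N$. The resulting combs are nested, and they converge to points where the dilatation blows up.

\paragraph{Applications.} For hyperbolic groups, the absence of local cut points turns out to be necessary as well as sufficient. Boundaries are always equipped with visual metrics.

\begin{thm}\label{thm:Groups}
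Let $G$ be a one-ended hyperbolic group with $\Cdim\partial G<2$. The following are equivalent:
\begin{itemize}
\item[(1)] every homeomorphism of $\partial G$ whose dilatation is finite at every point is quasisymmetric;
\item[(2)] $G$ is not virtually a surface group and has no splitting over a two-ended subgroup.
\end{itemize}
\end{thm}

Theorem~\ref{thm:Dichotomy} also removes the global assumption from the rigidity theorems of Bonk--Merenkov \cite{BM13} and Bonk--Kleiner--Merenkov \cite{BKM09}.

\begin{thm}\label{thm:Carpets}
\begin{itemize}
\item[(i)] Let $f$ be a homeomorphism of the standard square Sierpi\'nski carpet. Assume that $H_f(x,r)=O(r^{-1/5})$ as $r\to0$, for each $x$ outside a set of Hausdorff dimension less than $1$. Then $f$ is an isometry.
\item[(ii)] Let $f$ be a homeomorphism between the limit sets of two compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary. Assume that $H_f$ is finite outside a set of Hausdorff dimension less than $1$. Then $f$ is the restriction of a M\"obius transformation.
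\end{itemize}
\end{thm}

In (i), the implicit constant may depend on $x$. A version for bi-H\"older maps is given in Corollary~\ref{cor:Holder}.

\section{Preliminaries}

All our metric spaces are compact and have more than one point. We write $B(x,r)$ for the closed ball and $B^\circ(x,r)$ for the open ball. A family of points is \emph{$r$-separated} if its mutual distances are at least $r$. A \emph{continuum} is a non-empty compact connected set.

\subsection{Quasisymmetric maps and conformal dimension}\label{subsec:qs}

A \emph{distortion function} is a homeomorphism $\eta:[0,\infty)\to[0,\infty)$. A homeomorphism $f:X\to Y$ is \emph{$\eta$-quasisymmetric} if
$$
\frac{d(f(x),f(u))}{d(f(x),f(v))}\le\eta\left(\frac{d(x,u)}{d(x,v)}\right)
$$
for all distinct $x,u,v$. It is \emph{$\eta$-quasi-M\"obius} if $[f(\mathbf x)]\le\eta([\mathbf x])$ for every quadruple $\mathbf x=(x_1,x_2,x_3,x_4)$ of distinct points, where
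$$
[\mathbf x]:=\frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)}.
$$
We will use three standard facts.

\begin{itemize}
\item[(F1)] A quasi-M\"obius homeomorphism between bounded spaces is quasisymmetric \cite{Vai84}.
\item[(F2)] The modified cross-ratio
$$
\langle\mathbf x\rangle:=\frac{\min\{d(x_1,x_3),d(x_2,x_4)\}}{\min\{d(x_1,x_4),d(x_2,x_3)\}}
$$
and $[\mathbf x]$ bound each other through universal distortion functions \cite[Lemma~2.3]{BK02}. Hence either one may be used to define quasi-M\"obius maps, up to a controlled change of $\eta$.
\item[(F3)] If $f$ is a quasisymmetric homeomorphism between compact connected spaces, there are $C,\kappa\ge1$ such that $f$ and $f^{-1}$ are $\frac1\kappa$-H\"older and are quasisymmetric with distortion function $t\mapsto C\max\{t^\kappa,t^{1/\kappa}\}$ \cite[Chapter~11]{Hei01}.
\end{itemize}

\begin{definition}
A metric space is \emph{$p$-homogeneous} if there is a constant $A$ such that, for all $0<r\le R$, every $r$-separated subset of a ball of radius $R$ has at most $A(R/r)^p$ points. The \emph{conformal dimension} $\Cdim X$ is the infimum of the numbers $p$ such that $X$ is quasisymmetric to a $p$-homogeneous space.
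\end{definition}

This is the conformal Assouad dimension. For compact connected doubling spaces, it agrees with the Ahlfors regular conformal dimension; see \cite{MT10}. Every Ahlfors $p$-regular space is $p$-homogeneous.

\subsection{Annularly connected spaces}\label{subsec:annular}

The next definition is a form of the annular linear connectivity used by Mackay \cite{Mac10}.

\begin{definition}\label{def:annular}
Let $L\ge1$. A compact metric space is \emph{$L$-annularly connected} if:
\begin{itemize}
\item[(A1)] any two points $u,v$ lie in a continuum of diameter at most $L\,d(u,v)$;
\item[(A2)] whenever $d(z,u)=d(z,v)=t>0$, the points $u,v$ lie in a continuum contained in $B(z,Lt)\setminus B^\circ(z,t/L)$.
\end{itemize}
It is \emph{annularly connected} if this holds for some $L$.
\end{definition}

We will often rely on the boundary bumping theorem in the following form. If a continuum $J$ meets $B^\circ(z,t)$, then every component of $J\setminus B^\circ(z,t)$ contains a point at distance exactly $t$ from $z$.

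\begin{lemma}\label{lem:avoid}
Let $X$ be $L$-annularly connected and let $0<t\le T$. Any two points of $B(z,T)\setminus B^\circ(z,t)$ lie in a continuum contained in $B(z,LT)\setminus B^\circ(z,t/L)$.
\end{lemma}

\begin{proof}
Join each of the two points to $z$ using (A1). By boundary bumping, each is joined inside $B(z,LT)\setminus B^\circ(z,t)$ to a point at distance $t$ from $z$. Join these two new points using (A2).
\end{proof}

\begin{lemma}\label{lem:metric}
Let $(X,d)$ be $L$-annularly connected.
\begin{itemize}
\item[(i)] Every space quasisymmetric to $X$ is annularly connected.
\item[(ii)] There is a metric $d'$ on $X$ with $d\le d'\le Ld$ whose closed balls are connected.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $d_1$ be a metric such that the identity $(X,d)\to(X,d_1)$ is $\eta$-quasisymmetric. The continuum given by (A1) has $d_1$-diameter at most $2\eta(L)d_1(u,v)$. If $d_1(z,u)=d_1(z,v)$, then $d(z,u)$ and $d(z,v)$ are uniformly comparable. Lemma~\ref{lem:avoid} joins $u$ to $v$ by a continuum on which $d(z,\cdot)$ is uniformly comparable to $d(z,u)$. On this continuum, $d_1(z,\cdot)$ is uniformly comparable to $d_1(z,u)$.

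$(ii)$ Let $d'(u,v)$ be the least diameter of a continuum containing $u$ and $v$. The minimum exists because the continua of $X$ form a compact set for the Hausdorff distance. Then $d'$ is a metric and $d\le d'\le Ld$. A continuum realising $d'(u,v)$ lies in the closed $d'$-ball of radius $d'(u,v)$ around $u$, so closed $d'$-balls are connected.
\end{proof}

Following \cite{Kle06,BK13}, we call $X$ \emph{approximately self-similar} if there is $L_0\ge1$ such that, for all $z\in X$ and $0<R\le\diam X$, the rescaled ball $(B^\circ(z,R),d/R)$ is $L_0$-biLipschitz to an open subset of $X$. The next lemma is the usual compactness argument; compare \cite{Mac10} for boundaries of groups.

\begin{lemma}\label{lem:selfsimilar}
A compact, connected, locally connected, approximately self-similar space without local cut points is annularly connected.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many connected open sets $V_i$ of diameter less than $1/(2L_0)$. Choose $\sigma\in(0,1)$ such that every closed ball of radius $\sigma$ lies in some $V_i$. Consider the compact set of triples $(z',u',v')$ such that $d(z',u')$ and $d(z',v')$ belong to $[\sigma/L_0^2,\sigma]$. Each such triple lies in some $V_i$. The set $V_i\setminus\{z'\}$ is open and connected, so it contains a path from $u'$ to $v'$. By local connectedness and compactness, there is $\gamma>0$ such that $V_i$ and the path can always be chosen with the path at distance at least $\gamma$ from $z'$.

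Let $d(z,u)=d(z,v)=t\le t_0:=\sigma\diam(X)/L_0$, and set $R:=L_0t/\sigma$. Let $\phi$ be an $L_0$-biLipschitz map from $(B^\circ(z,R),d/R)$ onto an open subset of $X$. Then $(\phi(z),\phi(u),\phi(v))$ is one of the above triples. The corresponding set $V_i$ is connected, contains $\phi(z)$, and is too small to meet the frontier of the open set $\phi(B^\circ(z,R/2))$. Hence it lies in this open set. Pulling back by $\phi$, we join $z$ to $u$ inside $B(z,R)$, and $u$ to $v$ inside $B(z,R)\setminus B^\circ(z,\gamma R/L_0)$. This proves (A1) and (A2) at scales $t\le t_0$.

At larger scales, (A1) holds because $X$ is a continuum. Property (A2) follows from boundary bumping and from (A2) at scale $t_0$, after increasing $L$.
\end{proof}

\subsection{Separating sets}

In the boundary of a hyperbolic group without local cut points, Lazarovich, Margolis and Mj \cite{LMM24} showed that minimal separating sets are uniformly perfect at small scales. Bensaid, Genevois and Tessera \cite{BGT26} used this to extract large separated families from separating sets. We need a weaker property of the same kind, which can be proved directly in every annularly connected space.

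\begin{lemma}\label{lem:separator}
For all $L,\Delta\ge1$ and every integer $N\ge1$, there exist $C\ge1$ and $\delta\in(0,1)$ with the following property. Let $X$ be $L$-annularly connected. Let $E,F\subset X$ be continua with
$$
\rho:=\min\{\diam E,\diam F\}>0\qquad\text{and}\qquad d(E,F)\le\Delta\rho,
$$
and let $e_0\in E$ be a point closest to $F$. If $S\subset X$ meets every continuum that meets both $E$ and $F$, then $S\cap B(e_0,C\rho)$ contains $N$ points that are $\delta\rho$-separated.
\end{lemma}

\begin{proof}
Set $C:=L(\Delta+1)+1$, $t_i:=(8L^2)^{-i}\rho/(4N)$ and $\delta:=t_N/\rho$. Let $z_1,\dots,z_n$ be any points of $X$, with $0\le n<N$. We will find a continuum in $B(e_0,C\rho)$ that meets $E$ and $F$ and stays at distance at least $t_N$ from all the $z_i$. This continuum meets $S$, so the required points can be chosen one after the other.

Since $E$ is connected, it contains a point at distance $k\rho/(2N)$ from $e_0$ for each $0\le k\le N$. Each ball $B^\circ(z_i,t_0)$ contains at most one of these points. So there is $e\in E\cap B(e_0,\rho/2)$ at distance at least $t_0$ from all the $z_i$. In the same way, we find such a point $e'\in F$ within $\rho/2$ of a point of $F$ closest to $e_0$. By (A1), the points $e,e'$ lie in a continuum $J_0$ of diameter at most $L(\Delta+1)\rho$.

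We now construct continua $J_1,\dots,J_n$ containing $e$ and $e'$, such that $J_i$ lies in the $t_{i-1}/4$-neighbourhood of $J_{i-1}$ and stays at distance at least $t_i$ from $z_1,\dots,z_i$. Given $J_{i-1}$, set $\tau:=Lt_i=t_{i-1}/(8L)$. If $J_{i-1}$ misses $B^\circ(z_i,\tau)$, take $J_i:=J_{i-1}$. Otherwise, the components of $e$ and $e'$ in $J_{i-1}\setminus B^\circ(z_i,\tau)$ both contain a point at distance $\tau$ from $z_i$. Let $J_i$ be the union of these components with a continuum joining them in $B(z_i,L\tau)\setminus B^\circ(z_i,t_i)$. Then $d(J_i,z_i)\ge t_i$, and every point of $J_i$ is within $(L+1)\tau\le t_{i-1}/4$ of $J_{i-1}$. In particular, $J_i$ stays at distance at least $3t_{i-1}/4\ge t_i$ from $z_1,\dots,z_{i-1}$.

As $\sum_i t_i/4\le\rho/2$, the continuum $J_n$ lies in $B(e_0,C\rho)$.
\end{proof}

\section{Proof of the main theorem}

In Sections~\ref{subsec:first} to~\ref{subsec:nested}, we assume that $X$ and $Y$ are $L$-annularly connected, that their closed balls are connected, and that they are respectively $p$-homogeneous and $q$-homogeneous with constant $A$, where $p,q>1$. We fix a number $\Lambda\ge10$. Constants may depend on $L,A,p,q,\Lambda$, but never on the homeomorphism $f:X\to Y$.

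\begin{definition}
An \emph{$f$-comb} with \emph{centre} $y\in Y$ and \emph{radii} $(r,s)$, where $r,s>0$, is a family of points $x_1,\dots,x_N\in X$, called its \emph{teeth}, such that:
\begin{itemize}
\item[(C1)] the teeth are $\Lambda r$-separated;
\item[(C2)] $d(y,f(x_i))\le s$ for every $i$;
\item[(C3)] each ball $B(x_i,r)$ contains a point $u$ with $d(y,f(u))\ge(\Lambda-1)s$.
\end{itemize}
An \emph{$f^{-1}$-comb} is defined symmetrically, with its centre in $X$ and its teeth in $Y$.
\end{definition}

Removing teeth from a comb yields a comb.

\subsection{Finding a first comb}\label{subsec:first}

\begin{lemma}\label{lem:pinch}
For every $\Delta\ge1$ and every integer $N\ge1$, there exists $D\ge1$ with the following property. Let $E,F\subset X$ be continua of positive diameter with $d(E,F)\le\Delta\min\{\diam E,\diam F\}$. If
$$
f(E)\subset B(y,s_0)\qquad\text{and}\qquad f(F)\cap B^\circ(y,Ds_0)=\emptyset
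$$
for some $y\in Y$ and $s_0>0$, then there is an $f$-comb with $N$ teeth.
\end{lemma}

\begin{proof}
Let $C,\delta,\rho,e_0$ be as in Lemma~\ref{lem:separator}, and set $r:=\delta\rho/\Lambda$. By homogeneity, $B(e_0,C\rho)$ is covered by at most $P:=\lceil A(2C\Lambda/\delta)^p\rceil$ closed balls of radius $r/2$. For each ball $B$ of this cover, set
$$
m(B):=\max_{u\in B}d(y,f(u)).
$$
Take $D:=(2\Lambda)^P$. The $P+1$ intervals $[s,\Lambda s]$, with $s=(2\Lambda)^ks_0$ and $0\le k\le P$, are pairwise disjoint. So one of them contains none of the numbers $m(B)$. Fix the corresponding $s$, and set
$$
S:=\{x\in X\mid d(y,f(x))=s\}.
$$
Since $s_0\le s\le Ds_0$, every continuum meeting $E$ and $F$ meets $S$. Lemma~\ref{lem:separator} provides $\Lambda r$-separated points $x_1,\dots,x_N\in S\cap B(e_0,C\rho)$. They satisfy (C1) and (C2). If $B$ is a ball of the cover containing $x_i$, then $B\subset B(x_i,r)$ and $m(B)\ge s$. By the choice of $s$, we have $m(B)>\Lambda s$, which gives (C3).
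\end{proof}

\begin{prop}\label{prop:nocomb}
For every integer $N\ge1$, there is a distortion function $\eta$ such that, if neither $f$ nor $f^{-1}$ has a comb with $N$ teeth, then $f$ is $\eta$-quasi-M\"obius.
\end{prop}

\begin{proof}
Fix $\Delta\ge1$, and let $D=D(\Delta)$ be large enough for Lemma~\ref{lem:pinch} to apply both to $f$ and to $f^{-1}$. We first show that, for every quadruple $\mathbf x$ of distinct points of $X$,
\begin{equation}\label{eq:cross}
\langle\mathbf x\rangle\ge\frac1\Delta\quad\Longrightarrow\quad\langle f(\mathbf x)\rangle>\frac{1}{2LD}.
\end{equation}
Suppose that this fails, and write $y_i:=f(x_i)$. Exchanging $x_1$ with $x_2$ and $x_3$ with $x_4$ changes neither side, so we may assume that $s_0:=d(y_1,y_3)\le d(y_2,y_4)$. Then $d(y_1,y_4)$ and $d(y_2,y_3)$ are at least $2LDs_0$. Hence $y_2$ and $y_4$ lie outside $B^\circ(y_1,LDs_0)$. By Lemma~\ref{lem:avoid}, they lie in a continuum $F'$ that misses $B^\circ(y_1,Ds_0)$.

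The continua $E:=f^{-1}(B(y_1,s_0))$ and $F:=f^{-1}(F')$ contain $\{x_1,x_3\}$ and $\{x_2,x_4\}$ respectively. Therefore
$$
\frac{d(E,F)}{\min\{\diam E,\diam F\}}\le\frac{1}{\langle\mathbf x\rangle}\le\Delta.
$$
Lemma~\ref{lem:pinch} now gives an $f$-comb with $N$ teeth. This contradiction proves \eqref{eq:cross}.

Exchanging $x_3$ with $x_4$ inverts $\langle\mathbf x\rangle$. So \eqref{eq:cross} shows that $\langle\mathbf x\rangle\le\Delta$ implies $\langle f(\mathbf x)\rangle<2LD$. Applied to $f^{-1}$, it shows that $\langle\mathbf x\rangle\le1/(2LD)$ implies $\langle f(\mathbf x)\rangle<1/\Delta$. Since $\Delta$ is arbitrary, $\langle f(\mathbf x)\rangle$ is bounded by a finite non-decreasing function of $\langle\mathbf x\rangle$ that tends to $0$ at $0$ and does not depend on $f$. Such a function is bounded above by a distortion function, and we conclude by (F2).
\end{proof}

\subsection{Reversing a comb}

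\begin{lemma}\label{lem:reverse}
Let $0<a<1/(q-1)$. The following holds for every sufficiently large integer $N$. Consider an $f$-comb with $N$ teeth, centre $y$ and radii $(r,s)$, and set
$$
M:=\lceil N^a\rceil,\qquad s':=\frac{s}{2\Lambda M}.
$$
Then at least $N/2$ of its teeth are centres of $f^{-1}$-combs with $M$ teeth and radii $(s',r)$. Moreover, the teeth of each of these new combs lie in $B(y,2s)$, and their distances to $y$ differ pairwise by at least $\Lambda s'$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_N$ be the teeth. Each set $f(B(x_i,r))$ is connected, so by (C2) and (C3) the function $d(y,\cdot)$ takes on it every value in $[s,2s]$. For $1\le i\le N$ and $1\le k\le2M$, choose
$$
y_{ik}\in f(B(x_i,r))\qquad\text{with}\qquad d(y,y_{ik})=s+k\Lambda s'.
$$
All these points lie in $B(y,2s)$. Call $(i,k)$ \emph{isolated} if $d(y_{ik},y_{jl})>s'$ for all $(j,l)\ne(i,k)$. By homogeneity, the number of isolated pairs is at most
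$$
A(2s/s')^q=A(4\Lambda M)^q.
$$
Since $a(q-1)<1$, we have $M^{q-1}=o(N)$. So this number is at most $NM/2$ when $N$ is large. Consequently, at least $N/2$ indices $i$ occur in at most $M$ isolated pairs.

Fix such an index $i$, and choose $M$ values of $k$ for which $(i,k)$ is not isolated. We check that the corresponding points $y_{ik}$ are the teeth of an $f^{-1}$-comb with centre $x_i$ and radii $(s',r)$. Their distances to $y$ differ pairwise by at least $\Lambda s'$, which gives (C1). We have $f^{-1}(y_{ik})\in B(x_i,r)$, which gives (C2). Finally, $B(y_{ik},s')$ contains a point $y_{jl}$ with $(j,l)\ne(i,k)$. Here $j\ne i$, because the points $y_{i1},\dots,y_{i,2M}$ are $\Lambda s'$-separated. Hence
$$
d\big(x_i,f^{-1}(y_{jl})\big)\ge d(x_i,x_j)-r\ge(\Lambda-1)r,
$$
which gives (C3).
\end{proof}

By symmetry, the lemma also applies to $f^{-1}$-combs, with any exponent $0<b<1/(p-1)$ in place of $a$.

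\subsection{Nested combs}\label{subsec:nested}

\begin{prop}\label{prop:nested}
Let $0<\beta<\frac1{q-1}-(p-1)$. There is an integer $N_*$ with the following property. If $f$ or $f^{-1}$ has a comb with $N_*$ teeth, then there exist a compact set $K\subset X$ of Hausdorff dimension at least $1$, and positive numbers $r_j\to0$ and $M_j$ with $M_jr_j^\beta\to\infty$, such that every $x\in K$ admits points $u_j,v_j$ with $v_j\to x$ and
\begin{equation}\label{eq:witness}
d(x,u_j)\le4r_j,\qquad d(x,v_j)\ge(\Lambda-4)r_j,\qquad\frac{d(f(x),f(u_j))}{d(f(x),f(v_j))}\ge M_j.
\end{equation}
\end{prop}

\begin{proof}
Choose $0<a<1/(q-1)$ and $0<b<1/(p-1)$ with $a-1/b>\beta$. In particular, $ab>1$. Fix an integer $N_0\ge2$ so large that Lemma~\ref{lem:reverse} applies, with exponent $a$, to all $f$-combs with at least $N_0$ teeth and, with exponent $b$, to all $f^{-1}$-combs with at least $N_0^a$ teeth. Take $N_*\ge\max\{N_0,N_0^a\}$. If the given comb is an $f^{-1}$-comb, reverse it once. After removing teeth, we obtain in both cases an $f$-comb with $N_0$ teeth. Let $(r_0,s_0)$ be its radii, and define
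$$
M_j:=\lceil N_j^a\rceil,\qquad N_{j+1}:=\lceil M_j^b\rceil,\qquad s_{j+1}:=\frac{s_j}{2\Lambda M_j},\qquad r_{j+1}:=\frac{r_j}{2\Lambda N_{j+1}}.
$$
We have $N_j^{ab}\le N_{j+1}\le2^{b+1}N_j^{ab}$. So $\log N_j$ grows exponentially, and $\log N_{j+1}/\log N_j\to ab$. It follows that
\begin{equation}\label{eq:scales}
\log\frac1{r_j}\sim\frac{ab}{ab-1}\log N_j\qquad\text{and}\qquad\frac{\log M_j}{\log(1/r_j)}\longrightarrow a-\frac1b>\beta.
\end{equation}
In particular, $M_jr_j^\beta\to\infty$.

\medskip\noindent
We construct inductively the \emph{combs of generation $j$}. They are $f$-combs with $N_j$ teeth and radii $(r_j,s_j)$, and the only comb of generation $0$ is the one above. In each comb of generation $j$, with centre $y$ say, \emph{select} $\lceil N_j/2\rceil$ teeth given by Lemma~\ref{lem:reverse}. Each selected tooth $z$ is the centre of an $f^{-1}$-comb with $M_j$ teeth and radii $(s_{j+1},r_j)$. By the lemma again, one tooth $y'\in B(y,2s_j)$ of this comb is the centre of an $f$-comb with $N_{j+1}$ teeth and radii $(r_{j+1},s_{j+1})$. We declare the latter to be of generation $j+1$, and we call its selected teeth the \emph{children} of $z$. They lie in $B(z,2r_j)$, and their distances to $z$ differ pairwise by at least $\Lambda r_{j+1}$.

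The \emph{cells of generation $j$} are the balls $B(z,3r_j)$, where $z$ runs over the selected teeth of generation $j$. The cell of a child is contained in the cell of its parent. By (C1) and induction, distinct cells of generation $j$ are at distance at least $(\Lambda-6)r_j\ge r_j$. Let $K$ be the set of points that lie in a cell of every generation. It is compact.

\begin{claim}
Every $x\in K$ admits points $u_j,v_j$ as in the statement.
\end{claim}

\begin{proof}[Proof of the claim]
Let $B(z_j,3r_j)$ be the cell of generation $j$ containing $x$, and let $y_j$ be the centre of the comb in which $z_j$ was selected. Since $y_{j+1}\in B(y_j,2s_j)$, the balls $B(y_j,3s_j)$ are nested. As $z_j\to x$ and $f(z_j)\in B(y_j,s_j)$, continuity gives $f(x)\in B(y_j,3s_j)$ for every $j$.

By (C3) for the tooth $z_j$, there is $u_j\in B(z_j,r_j)$ with $d(y_j,f(u_j))\ge(\Lambda-1)s_j$. Hence
$$
d(x,u_j)\le4r_j\qquad\text{and}\qquad d(f(x),f(u_j))\ge(\Lambda-4)s_j.
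$$
The point $y_{j+1}$ is a tooth of an $f^{-1}$-comb with centre $z_j$ and radii $(s_{j+1},r_j)$. By (C3) for this comb, there is $v_j\in X$ with $f(v_j)\in B(y_{j+1},s_{j+1})$ and $d(z_j,v_j)\ge(\Lambda-1)r_j$. Hence
$$
d(x,v_j)\ge(\Lambda-4)r_j\qquad\text{and}\qquad d(f(x),f(v_j))\le4s_{j+1}.
$$
These four inequalities imply \eqref{eq:witness}. The last one also gives $v_j\to x$, because $f^{-1}$ is continuous.
\end{proof}

It remains to estimate the dimension of $K$. Let $\mu$ be the probability measure on $K$ that gives equal mass to all cells of the same generation. A cell of generation $j$ has mass at most
$$
\frac{2^{j+1}}{N_0\cdots N_j}=C_0(4\Lambda)^jr_j,\qquad\text{where }C_0:=\frac{2}{N_0r_0}.
$$
Let $W\subset X$ be a closed set of diameter $t\in[r_{j+1},r_j)$. It meets at most one cell of generation $j$, say $B(z,3r_j)$. Consider the children of $z$ whose cells meet $W$. Their distances to $z$ lie in an interval of length $t+6r_{j+1}\le7t$, so there are at most $7t/(\Lambda r_{j+1})+1\le2t/r_{j+1}$ of them. Therefore
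$$
\mu(W)\le2C_0(4\Lambda)^{j+1}\,t.
$$
By \eqref{eq:scales}, $\log(1/r_j)$ grows exponentially in $j$. Since $t<r_j$, for every $\varepsilon>0$ there is thus a constant $C_\varepsilon$ with $\mu(W)\le C_\varepsilon t^{1-\varepsilon}$. By the mass distribution principle, $K$ has Hausdorff dimension at least $1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:Dichotomy}]
We write $d$ for the original metrics of $X$ and $Y$.

\medskip\noindent
$(i)$ By Lemma~\ref{lem:metric}, both spaces carry metrics $d'$ with connected closed balls such that $d\le d'\le L_1d$, for some constant $L_1$. These metrics are still annularly connected and homogeneous, with the same exponents. We apply the results above to them, with $\Lambda:=4L_1+6$. Let $N_*$ be given by Proposition~\ref{prop:nested}.

If neither $f$ nor $f^{-1}$ has a comb with $N_*$ teeth, then Proposition~\ref{prop:nocomb} shows that $f$ is quasi-M\"obius for the metrics $d'$, hence for the metrics $d$, with a distortion function independent of $f$.

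Otherwise, let $K$ be given by Proposition~\ref{prop:nested}. Its Hausdorff dimension is the same for $d$ and $d'$. Let $x\in K$, and set $\rho_j:=d(x,v_j)$, which tends to $0$. By \eqref{eq:witness}, we have $d(x,u_j)\le4r_j\le\rho_j$. Therefore
$$
H_f(x,\rho_j)\ge\frac{d(f(x),f(u_j))}{d(f(x),f(v_j))}\ge\frac{M_j}{L_1},
$$
and $\rho_j^\beta H_f(x,\rho_j)\ge M_jr_j^\beta/L_1\to\infty$.

\medskip\noindent
$(ii)$ By the definition of conformal dimension and Lemma~\ref{lem:metric}, there are metrics $d'$ on $X$ and $Y$, quasisymmetric to the metrics $d$, that satisfy the standing assumptions of this section. Let $C,\kappa$ be given by (F3) for both changes of metric. Choose $\Lambda\ge10$ with $C(4/(\Lambda-4))^{1/\kappa}\le1$, and fix $0<\beta_0<\frac1{q-1}-(p-1)$.

As before, either $f$ is quasi-M\"obius with a distortion function independent of $f$, or Proposition~\ref{prop:nested} applies to the metrics $d'$ with exponent $\beta_0$. In the second case, $K$ has Hausdorff dimension at least $1/\kappa$ for $d$. Let $x\in K$ and $\rho_j:=d(x,v_j)\to0$. By \eqref{eq:witness} and (F3), there is $c>0$ such that
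$$
d(x,u_j)\le\rho_j,\qquad\rho_j\ge c\,r_j^{\kappa},\qquad\frac{d(f(x),f(u_j))}{d(f(x),f(v_j))}\ge\frac{M_j^{1/\kappa}}{C}.
$$
So $\rho_j^{\beta_0/\kappa^2}H_f(x,\rho_j)$ is at least a constant multiple of $(M_jr_j^{\beta_0})^{1/\kappa}$, which tends to infinity. We take $\beta:=\min\{\beta_0/\kappa^2,1/\kappa\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Intro}]
The self-similar spaces in the statement are annularly connected by Lemma~\ref{lem:selfsimilar}. Since $X$ and $Y$ are connected, their conformal dimensions are at least $1$. Choose $p>\Cdim X$ and $q>\Cdim Y$ with $(p-1)(q-1)<1$. A homeomorphism whose dilatation is finite everywhere cannot satisfy the second alternative of Theorem~\ref{thm:Dichotomy}$(ii)$. So it is quasi-M\"obius, and it is quasisymmetric by (F1).
\end{proof}

\section{Applications to boundaries and carpets}

We prove Theorem~\ref{thm:Groups} in Section~\ref{subsec:groups} and Theorem~\ref{thm:Carpets} in Section~\ref{subsec:carpets}. Section~\ref{subsec:examples} contains the examples showing that the threshold is sharp.

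\subsection{Boundaries of hyperbolic groups}\label{subsec:groups}

Let $G$ be a one-ended hyperbolic group. Its boundary is connected and locally connected \cite{BM91,Swa96}, and it is approximately self-similar \cite{BK13}. By Bowditch \cite{Bow98}, $\partial G$ has no local cut point if $G$ satisfies condition $(2)$ of Theorem~\ref{thm:Groups}. If $G$ does not satisfy this condition, then it contains an element $c$ of infinite order, with fixed points $c^\pm$, such that $\partial G\setminus\{c^+,c^-\}$ is disconnected and has finitely many components.

\begin{proof}[Proof of Theorem~\ref{thm:Groups}]
The implication $(2)\Rightarrow(1)$ follows from these facts and Theorem~\ref{thm:Intro}.

Assume that $(2)$ fails, and let $c$ be as above. After passing to a power, $c$ preserves a component $U$ of $\partial G\setminus\{c^+,c^-\}$. The set $P:=U\cup\{c^+,c^-\}$ is a proper closed subset of $\partial G$. Let $\tau$ be the homeomorphism equal to $c$ on $P$ and to the identity elsewhere.

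Say that a homeomorphism $h$ is \emph{biLipschitz at $x$} if the ratio $d(h(x),h(z))/d(x,z)$ stays bounded away from $0$ and $\infty$ as $z\to x$. This implies $H_h(x)<\infty$. The elements of $G$ act on $\partial G$ by biLipschitz maps, so every conjugate of a power of $\tau$ by an element of $G$ is biLipschitz at every point.

Fix $x_0\in\partial G$ and pairwise disjoint closed balls $B_j$ converging to $x_0$, with $x_0\notin B_j$ and $\diam B_j/d(x_0,B_j)\to0$. The pairs of fixed points of elements of infinite order are dense in $\partial G\times\partial G$. So north-south dynamics provides elements $g_j\in G$ with $g_jP\subset B_j$. Choose $z_j\in g_jU$, and then an integer $n_j$ so large that
\begin{equation}\label{eq:twist}
d\big(g_j\tau^{n_j}g_j^{-1}(z_j),\,g_jc^+\big)\le d(z_j,g_jc^+)^j.
\end{equation}
Let $f$ be the homeomorphism equal to $g_j\tau^{n_j}g_j^{-1}$ on each $B_j$ and to the identity elsewhere. It is biLipschitz at every point other than $x_0$. It is also biLipschitz at $x_0$, because $d(f(z),z)=o(d(x_0,z))$ as $z\to x_0$. So its dilatation is finite everywhere. On the other hand, $f$ fixes each point $g_jc^+$, so \eqref{eq:twist} shows that $f^{-1}$ is not H\"older. By (F3), $f$ is not quasisymmetric.
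\end{proof}

\subsection{Carpets}\label{subsec:carpets}

\begin{proof}[Proof of Theorem~\ref{thm:Carpets}]
$(i)$ The square carpet satisfies the assumptions of Lemma~\ref{lem:selfsimilar}, and it is Ahlfors regular of dimension $p=\log8/\log3$. We have
$$
\frac1{p-1}-(p-1)=0.227\ldots>\frac15.
$$
By Theorem~\ref{thm:Dichotomy}$(i)$ with $\beta=1/5$, together with (F1), the map $f$ is quasisymmetric. Every quasisymmetric homeomorphism of the square carpet is an isometry \cite{BM13}.

$(ii)$ The two limit sets are homeomorphic to the carpet and quasisymmetric to boundaries of hyperbolic groups. So they are annularly connected, by Lemmas~\ref{lem:selfsimilar} and~\ref{lem:metric}. They are Ahlfors regular, of dimensions less than $2$ \cite{Sul84}. By Theorem~\ref{thm:Dichotomy}$(i)$ and (F1), $f$ is quasisymmetric. Both sets have zero area and are complements of unions of disjoint round open discs. Every quasisymmetric homeomorphism between two such sets is the restriction of a M\"obius transformation \cite{BKM09}.
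\end{proof}

The explicit exponent of Theorem~\ref{thm:Dichotomy} also gives a rigidity statement for H\"older maps.

\begin{cor}\label{cor:Holder}
Let $X$ and $Y$ be annularly connected and $p$-homogeneous, with $1<p<2$, and let $p-1<\alpha\le1$. If a homeomorphism $f:X\to Y$ and its inverse are $\alpha$-H\"older, then $f$ is quasisymmetric. In particular, a homeomorphism of the square carpet that is $\frac9{10}$-H\"older together with its inverse is an isometry.
\end{cor}

\begin{proof}
The assumption gives $H_f(x,r)=O(r^{\alpha-1/\alpha})$. The function $t\mapsto1/t-t$ is decreasing, so we can choose $\beta$ with $1/\alpha-\alpha<\beta<1/(p-1)-(p-1)$. Theorem~\ref{thm:Dichotomy}$(i)$ and (F1) apply. For the square carpet, $p-1=0.892\ldots$, and we conclude by \cite{BM13}.
\end{proof}

\subsection{Examples}\label{subsec:examples}

\begin{ex}\label{ex:sphere}
On the round sphere $\mathbb S^2$, finite dilatation does not imply quasisymmetry. Choose discs $B_j$ as in the proof of Theorem~\ref{thm:Groups}. On $B_j$, apply a diffeomorphism supported in its interior whose dilatation exceeds $j$ at some point. The resulting homeomorphism is biLipschitz at every point, but its dilatation is unbounded.
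\end{ex}

The last example is a compact version of the familiar shears of Rickman's rug.

\begin{ex}\label{ex:torus}
Let $\omega(t)$ be either $t^\alpha$, with $0<\alpha<1$, or $t\log(e/t)$. Equip $X:=(\mathbb R/\mathbb Z)^2$ with the metric
$$
d\big((x,y),(x',y')\big):=\max\{|x-x'|,\ \omega(|y-y'|)\},
$$
where $|\cdot|$ is the distance in $\mathbb R/\mathbb Z$. Balls are connected and small spheres are boundaries of rectangles, so $X$ is annularly connected. For $\omega(t)=t^\alpha$, the space is approximately self-similar. Being the product of a circle with an Ahlfors $\frac1\alpha$-regular space, it has conformal dimension $1+1/\alpha$ (see \cite{MT10}), which can be any number greater than $2$. For $\omega(t)=t\log(e/t)$, it is $p$-homogeneous for every $p>2$ and has topological dimension $2$, so $\Cdim X=2$.

Let $g:\mathbb R/\mathbb Z\to[-\frac14,\frac14]$ be a differentiable function with $g(0)=0$ and $g(y)=y^2\sin(e^{1/y^2})$ for small $y\ne0$. Set $f(x,y):=(x+g(y),y)$. At each $y_0$, we have $|g(y)-g(y_0)|=o(\omega(|y-y_0|))$. So $d(f(z),f(z_0))/d(z,z_0)\to1$ as $z\to z_0$, and $H_f=1$ everywhere.

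However, $g$ is not H\"older for any exponent, so there are arbitrarily close points $y,y'$ for which $|g(y)-g(y')|/\omega(|y-y'|)$ is arbitrarily large. The points $(0,y')$ and $(\omega(|y-y'|),y)$ are at the same distance from $(0,y)$. Their images are at distances $|g(y)-g(y')|$ and $\omega(|y-y'|)$ from $f(0,y)$. Thus $f$ is not quasisymmetric.
\end{ex}

\end{document}
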